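# Long cycles and split-and-merge for random stirring in every dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that random stirring on $\mathbb Z^d$ has infinite cycles at all large times in every dimension $d\ge3$. On the torus, at any large fixed time, the cycle lengths are macroscopic, converge to the Poisson–Dirichlet law $\mathsf{PD}(1)$, and evolve by the canonical split-and-merge process.

## 1. Introduction

Put independent rate-one Poisson clocks on the edges of $\mathbb Z^d$, or of the torus $\mathbb T=(\mathbb Z/L)^d$ of volume $N=L^d$. When a clock rings, the particles at the two ends of its edge are exchanged. Let $\pi_\beta(x)$ be the position at time $\beta$ of the particle started at $x$.

Motivated by the quantum Heisenberg ferromagnet, Tóth [13] conjectured that $\pi_\beta$ has infinite cycles when $d\ge3$ and $\beta$ is large. Goldschmidt, Ueltschi and Windridge [5] conjectured Poisson–Dirichlet statistics on the torus. Ioffe and Tóth [7] conjectured that the long cycles evolve by split-and-merge.

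**Previous results.** Schramm [11] proved the Poisson–Dirichlet law on the complete graph. Angel [1] and Hammond [6] found infinite cycles on trees. Ioffe and Tóth [7] proved the split-and-merge limit on the torus in equilibrium, that is, for $\beta=\infty$. Elboim and Sly [3] proved that infinite cycles exist for $d\ge5$ and large $\beta$, and they have announced the Poisson–Dirichlet law for $d\ge5$ [4]. The method of [3] uses the fact that a random walk in $d\ge5$ avoids its past with positive probability. To my knowledge, infinite cycles in $d=3,4$ were open, as was the dynamical conjecture in every dimension.

**Results.** For the process on $\mathbb Z^d$ let
$$m(\beta)=\mathbb P(0\text{ lies on an infinite cycle}),\qquad \alpha(\beta)=\mathbb P(0,e_1\text{ lie on different infinite cycles}).$$
On the torus let $\mathbf p^L(\beta)$ be the decreasing list of cycle lengths divided by $N$.

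A *split-and-merge step* on partitions of $1$ picks two parts independently, with probabilities equal to their sizes. It merges them if they differ, and otherwise splits the part uniformly. Let $\zeta$ be the process that makes such steps at rate one, started from $\mathsf{PD}(1)$.

**Theorem 1.** *For every $d\ge3$ there are $\beta_0,c>0$ such that $m(\beta)\ge1-\beta^{-c}$ for $\beta\ge\beta_0$. In particular $\pi_\beta$ almost surely has infinite cycles. The function $m$ is continuous on $[\beta_0,\infty)$.*

**Theorem 2.** *Let $d\ge3$ and $\beta\ge\beta_0$. Then $0<\alpha(\beta)<1$ and, as $L\to\infty$,*
$$\frac{\mathbf p^L(\beta)}{m(\beta)}\Rightarrow\mathsf{PD}(1),\qquad\left(\frac{\mathbf p^L(\beta+t/(dN))}{m(\beta)}\right)_{t\ge0}\Rightarrow\big(\zeta(\alpha(\beta)t)\big)_{t\ge0},$$
*in $\ell^\infty$ and in the associated Skorokhod topology.*

This settles the large-time part of Conjectures 1(ii), 2 and 3 of [7], apart from monotonicity of $m$. It also shows that Conjecture 3 needs the time change $\alpha(\beta)$. We do not prove that there is a single critical time, and we do not treat $d=2$ or cycle-weighted measures.

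**Method.** We regard the long cycles as an electrical network, joined wherever two of them touch. Stirring for a further time of order $1/s$ rewires each cycle about once every $s$ sites. A new cycle then follows a random walk on the old network for $s^{1+b}$ steps. This needs only that two strands touch along a small *fraction* of their length, which remains true in three dimensions.

Matrix concentration turns this observation into a Sobolev inequality at the next scale, and the Sobolev inequality in turn limits how much strands touch (Section 3). Section 4 starts the induction. Section 5 removes rare local defects by resampling. Section 6 treats the macroscopic scale.

Property (C) below is a relative of the pair proximity property in [3]. The use of matrix concentration follows an idea from spectral sparsification [12]. The resampling argument is that of Moser and Tardos [9], and the balance of splits against merges in Section 6 goes back to [11].

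**Tools.** We use Cheeger's inequality, the lattice Nash inequality, the isoperimetric inequality in a cube, and the torus Sobolev inequality $\|F-\bar F\|_6\le C\|\nabla F\|_2$ for $d\ge3$. We also use the following results.

* [8, Prop. VIII.1.7] The probability that two stirring particles both lie in a given set is at most the product of the individual probabilities.
* [14] If $Y$ is a sum of independent positive semidefinite $N\times N$ matrices of norm at most $1$, and $\|\mathbb EY\|\le\mu$, then $\mathbb P(\|Y\|\ge x)\le N(e\mu/x)^x$ for $x\ge e\mu$.
* [10, Thm. 4.2] Let $X$ be a bounded symmetric matrix function of independent variables. Obtain $X^{(j)}$ by resampling the $j$th variable, and put $\mathbf V=\frac12\sum_j\mathbb E'(X-X^{(j)})^2$, where $\mathbb E'$ averages over the resampling. Then $\mathbb E\operatorname{tr}(X-\mathbb EX)^{2k}\le(4k)^k\,\mathbb E\operatorname{tr}\mathbf V^k$.
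* [2] $\mathsf{PD}(1)$ is the only invariant law of the split-and-merge step on partitions of $1$.

**Conventions.** Norms of functions are $\ell^2$ norms for counting measure, and lattice distances are $\ell^\infty$ distances. Constants $C,c$ depend only on $d$ unless stated otherwise. Scales are large integers.

When $N$ is bounded by a fixed power of $s$, an event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(s^{-k})$ for every $k$. We freely intersect polynomially many such events.

Fix $a=1/100$, a small $b>0$, and $\varepsilon=b/1000$. At scale $s$ put
$$n=s^b,\qquad T=T(s)=s^{1+b/10},\qquad u=\lceil\sqrt s\,\rceil,\qquad w=\lfloor s/n\rfloor .$$
The notation $n^{O(1)}$ always has an absolute exponent. We take $b$ so small that the finitely many such factors below are at most $s^{a/100}$.

## 2. The network of long cycles

Let $\sigma$ be a permutation of $\mathbb T$. Write $\mathcal C(x)$ for the cycle of $x$. Write $d_\sigma(x,y)$ for the distance along a cycle, which is infinite between different cycles. A *segment* is a set of consecutive sites of a cycle. For adjacent sites $x,y$ put
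$$\ell(x,y)=\min\{d_\sigma(x,y),|\mathcal C(y)|\}.$$
A *pair from* a set $\gamma$ is an ordered adjacent pair $(x,y)$ with $x\in\gamma$.

At scale $s$, let $\Lambda$ be the union of the cycles longer than $T$. A *contact* is a lattice edge $xy$ inside $\Lambda$ with $d_\sigma(x,y)>T$. The *network* is the graph on $\Lambda$ formed by the contacts and the edges $\{x,\sigma x\}$. For $f:\Lambda\to\mathbb R$ define
$$\mathcal E(f)=\sum_{\text{contacts }xy}(f(x)-f(y))^2+\frac1s\sum_{i=1}^s\|f\circ\sigma^i-f\|^2 .$$

We track five properties. Put $\delta_s=1-1/\log s$.

* **(C$_s$)** Any two disjoint segments of length at most $s$ are joined by at most $s^{1-a}$ lattice edges.
* **(M$_s$)** From each segment of length at most $s$ there are at most $s^{1-a/4}$ pairs with $s<\ell\le T$.
* **(D$_s$)** From each segment $\gamma$ of length at most $s$ there are at most $\delta_s|\gamma|+s^{1-a/8}$ pairs with $\ell\le T$.
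* **Sob$(K)$** For all $f$ and all $S\subset\Lambda$, we have $\|f-\bar f\|_S^2\le K(1+|S|^{3/4}/s)\,\mathcal E(f)$, where $\bar f$ is the mean over $\Lambda$.
* **Ext$(r)$** Every site is within distance $r$ of $\Lambda$, and every $f$ has an extension $F$ to $\mathbb T$ with $\|\nabla F\|^2\le r\,\mathcal E(f)$.

The *strong* forms of the first three replace $s^{1-a}$, $s^{1-a/4}$, $s^{1-a/8}$ by $s^{1-a-b/2}$, $s^{1-a/3}$, $s^{1-a/5}$.

We write FK$(K,v)$ for the Faber–Krahn inequality $\|f\|^2\le K(1+v^{3/4}/s)\mathcal E(f)$ for all $f$ supported on at most $v$ sites.

**Lemma 2.1.**

(a) *We have $\mathcal E(f)\le C\|f\|^2$, and $\|f\circ\sigma^i-f\|^2\le C\mathcal E(f)$ for $i\le4s$. If $f_1$ is obtained by averaging $f$ over disjoint segments with lengths in $[k,2k)$, where $k\le s$, then $\|f-f_1\|^2\le C\mathcal E(f)$.*

(b) *Under (C$_s$), the sum of $(f(x)-f(y))^2$ over all lattice edges inside $\Lambda$ is at most $C\mathcal E(f)$.*

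(c) *If the inequality in Sob$(K)$ holds with some constant $c(f)$ in place of $\bar f$, then Sob$(4K)$ holds, and so does FK$(4K,v)$ for $v\le|\Lambda|/2$. Conversely, FK$(K,v)$ for all $v\le|\Lambda|/2$ implies Sob$(CK\log N)$.*

*Proof.* (a) The first bound is immediate. For $i\le s/2$, average the inequality
$$\|f\circ\sigma^i-f\|\le\|f\circ\sigma^j-f\|+\|f\circ\sigma^{i+j}-f\|$$
over $j\le s/2$. The triangle inequality extends the result to $i\le 4s$. Finally, $\|f-f_1\|^2\le k^{-1}\sum_{i\le2k}\|f\circ\sigma^i-f\|^2$.

(b) By (a) we may assume that $f$ is constant on pieces with lengths in $[s,2s)$. The squared differences between consecutive pieces sum to at most $C\mathcal E(f)/s$. An edge that is not a contact joins pieces at most $T/s+1$ apart. Consecutive pieces are joined by at most $Cs$ edges, and other pairs by at most $Cs^{1-a}$. Now use Cauchy–Schwarz and $(T/s)^3\le s^a$.

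(c) Taking $S=\Lambda$ bounds $|\bar f-c(f)|$ and gives Sob$(4K)$. For FK, take $S$ to be the support of $f$ together with equally many other sites.

For the converse, subtract a median and treat the positive and negative parts separately. For $f\ge0$ let $f_j$ be its $2^j$-th largest value. Applying FK to the truncation of $f$ between the levels $f_{j+1}$ and $f_j$ gives
$$2^j(f_j-f_{j+1})^2\le CK(1+2^{3j/4}/s)\mathcal E(f).$$
Hence $f_j^2\le CK(2^{-j}+2^{-j/4}/s)\mathcal E(f)$. Sum over the $|S|$ largest values. ∎

**Lemma 2.2.**

(a) *Assume (M$_k$) for $u\le k\le s$. From a segment $\gamma$ of length at most $s$ there are at most $C|\gamma|u^{-a/4}+Cs^{1-a/4}$ pairs with $u<\ell\le T$. If (D$_u$) also holds, then strong (D$_s$) holds.*

(b) *Assume (M$_s$) and (D$_s$). At most $CNs^{-a/4}$ sites have cycle length in $(s,T]$, and at most $CNs^{-a/4}$ edges have $s<d_\sigma\le T$.*

*Proof.* (a) Cover $(u,T]$ by boundedly many intervals $(k,T(k)]$. For each of them cut $\gamma$ into pieces of length at most $k$. For (D$_s$), also cut $\gamma$ into pieces of length at most $u$, and note that $\delta_u+Cu^{-a/8}\le\delta_s$.

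(b) By (M$_s$), at most $2Ns^{-a/4}$ pairs $(x,y)$ have $|\mathcal C(x)|>s$ and $s<\ell(x,y)\le T$. These include the edges in question. By (D$_s$), a cycle of length $k\in(s,T]$ has at least $k$ edges to $\Lambda$, and each gives such a pair. ∎

## 3. One renormalisation step

Throughout this section $N$ is at most a fixed power of $s$, and $\sigma$ is a fixed permutation satisfying

> **(H)** (C$_k$) and (M$_k$) for $u\le k\le s$; (D$_s$); Sob$(K)$ with $1\le K\le s^{b/100}$; and $|\Lambda|\ge s^{1.3}$.

Let $p=p(d)$ be a small constant, let $\rho\in[p/(2s),p/s]$, and let $t\in[ns,2ns]$. Let $\tau$ be the stirring permutation at time $\rho$, and put $\pi=\tau\sigma$. Primes, as in $\Lambda',\mathcal E',T'$, refer to $\pi$ at scale $t$. Note that $T/s=n^{1/10}$ and $T'/s\le n^{1.2}$.

**Proposition 3.1.** *W.o.p. $\pi$ satisfies strong (C$_t$), strong (M$_t$), Sob$(CK)$ and $|\Lambda'|\ge c|\Lambda|$. On the same event, if $\sigma$ satisfies Ext$(r)$ and neither permutation moves a site further than $\Delta$, then $\pi$ satisfies Ext$(r(t\Delta)^C)$.*

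### 3.1 Blocks and a deterministic transfer lemma

Call an edge $xy$ *minor* if $\min\{\ell(x,y),\ell(y,x)\}\le u$. If $R$ is a union of $n^{O(1)}$ segments of length at most $s$, then
$$\#\{\text{pairs from }R\text{ with }u<\ell\le T\}\le n^{O(1)}s^{1-a/8},\tag{1}$$
$$\#\{\text{edges inside }R\text{ with }d_\sigma>u\}\le n^{O(1)}s^{1-a/2}.\tag{2}$$
The first bound is Lemma 2.2(a). For the second, make the segments disjoint and apply (C$_s$) between them. Within each segment, bisect repeatedly down to length $u$ and apply (C$_k$) to the two halves.

Cut each cycle of $\sigma$ into *blocks* with lengths in $[w,2w)$. A cycle shorter than $w$ is a single block. By (D$_s$), each block $B\subset\Lambda$ has at least $|B|$ contacts.

For $h$ constant on the blocks of $\Lambda$, let $Ah(B)$ be the average of $h$ over the far ends of the contacts of $B$. Let $\mathcal E^c$ be the contact part of $\mathcal E$. Then
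$$\|h-Ah\|^2\le2\mathcal E^c(h),\qquad\mathcal E(Ah)\le C\mathcal E(h),\qquad(\operatorname{osc}Ah)^2\le s^{-1-a/2}\mathcal E(h).\tag{3}$$
The first bound is Jensen's inequality, and it implies the second. By (C$_{2w}$), $Ah(B)$ is an average of $h$ with weight at most $2w^{-1-a}$ per site. So Sob$(K)$ gives $|Ah(B)-\bar h|^2\le CKw^{-1-a}\mathcal E(h)$, which proves the third.

Given a union $\mathcal D\subset\Lambda$ of blocks, call a term of $\mathcal E$ *lost* if it is a contact touching $\mathcal D$, or a pair $(x,\sigma^ix)$ with one of $x,\dots,\sigma^ix$ in $\mathcal D$. Write $\mathcal E=\mathcal E_{\rm kept}+\mathcal E_{\rm lost}$.

**Lemma 3.2.** *There is $\delta=\delta(d)>0$ with the following property. Let $t\ge s$ be any scale and $\pi$ any permutation satisfying (C$_t$). Suppose that $\Lambda\setminus\mathcal D\subset\Lambda'$, that $\pi x=\sigma x$ whenever $x,\sigma x\in\Lambda\setminus\mathcal D$, and that*

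1. *each block $B\subset\Lambda$ has at most $\delta|B|$ contacts with $\mathcal D$;*
2. *$\mathcal E_{\rm lost}(Ah)\le\delta\mathcal E(h)$ for all block-constant $h$;*
3. *each $\pi$-segment of length $t$ in $\Lambda'$ has at least $t/(4d)$ sites in or adjacent to $\Lambda\setminus\mathcal D$.*

*Then $|\Lambda'|\ge c|\Lambda|$, and for every $f$ on $\Lambda'$ there is a block-constant $h$ with*
$$\|f-Ah\|^2_{\Lambda\setminus\mathcal D}+\mathcal E(h)\le C\mathcal E'(f).\tag{4}$$
*Suppose further that for every $f$ there is $V$ on $\Lambda$ with*
$$\|f-V\|^2_{\Lambda\setminus\mathcal D}+(t/s)\,\mathcal E(V)\le C\mathcal E'(f).\tag{5}$$
*Then the conclusions about Sob and Ext in Proposition 3.1 hold.*

*Proof.* By condition 1, each block $B$ has at least $|B|/2$ contacts with $\Lambda\setminus\mathcal D\subset\Lambda'$. This gives the size of $\Lambda'$ and the density required in Ext.

Off $\mathcal D$ let $h$ be the block average of $f$. By Lemma 2.1 applied to $\pi$,
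$$\|f-h\|^2_{\Lambda\setminus\mathcal D}+\mathcal E_{\rm kept}(h)\le C\mathcal E'(f).$$
On $\mathcal D$ define $h$ by $h=Ah$. This equation has a unique solution by condition 1. The function $g=h-Ah$ vanishes on $\mathcal D$, so conditions 1 and 2 give
$$\tfrac12\|g\|^2\le\mathcal E^c(h)\le\mathcal E_{\rm kept}(h)+2\delta\mathcal E(h)+2\delta\|g\|^2,$$
$$\mathcal E(h)\le\mathcal E_{\rm kept}(h)+2\delta\mathcal E(h)+C\|g\|^2.$$
For small $\delta$ these imply $\|g\|^2+\mathcal E(h)\le C\mathcal E_{\rm kept}(h)$, which proves (4).

Cut the cycles in $\Lambda'$ into pieces with lengths in $[t,2t)$. Map each piece evenly onto the sites given by condition 3, and then move to a neighbour if necessary. This defines a map $q:\Lambda'\to\Lambda\setminus\mathcal D$ of bounded multiplicity. By Lemma 2.1, $\|f-f\circ q\|^2\le C\mathcal E'(f)$. For $S\subset\Lambda'$, (5) now gives
$$\|f-\bar V\|_S^2\le C\mathcal E'(f)+C\|V-\bar V\|^2_{q(S)}\le CK(1+|S|^{3/4}/t)\mathcal E'(f).$$

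For Ext, extend $V$ to $F$ with $\|\nabla F\|^2\le r\mathcal E(V)$. The map $q$ moves sites by at most $2t\Delta+1$, so $\|F\circ q-F\|^2_{\Lambda'}\le(t\Delta)^C\|\nabla F\|^2$. Hence $\|f-F\|_{\Lambda'}^2\le r(t\Delta)^C\mathcal E'(f)$. Redefine $F$ to equal $f$ on $\Lambda'$. ∎

### 3.2 The walk on the network

Let $X$ be the following Markov chain on $\Lambda$. From $x$ it moves to $\sigma x$, and in the same step it *jumps* across each contact at $\sigma x$ with probability $\rho$. Its kernel $P$ is doubly stochastic. Let $\mathbf E$ denote expectation summed over all starting points, and put
$$\phi_i(F)=\mathbf E(F(X_i)-F(X_0))^2=2\langle F,F-P^iF\rangle,\qquad Q_m=\frac1m\sum_{i<m}P^i.$$

**Lemma 3.3.** *Let $m\ge s$ and $\phi_*=\max_{i\le2m}\phi_i(F)$. Then*
$$\|Q_mF-F\|^2\le\phi_*,\qquad\mathcal E(Q_mF)\le C(s/m)\phi_*.$$
*There is an independent random time, at most $T$, at which the law of $X$ from any starting point has squared $\ell^2$ norm at most $Cs^{-1.3}$.*

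*Proof.* Jensen's inequality gives $\|P^iF-F\|^2\le\phi_i(F)$, and hence the first bound. For $V=Q_mF$ and $j\le s$,
$$\phi_j(V)=\frac2m\sum_{i<j}\langle V,P^iF-P^{m+i}F\rangle\le\frac{Cj\phi_*}m,$$
as one sees by writing $V=F+(V-F)$. The chain makes no jump in $s$ steps with probability at least $1/2$. Therefore $\mathcal E(V)\le Cs\phi_1(V)+C\max_{j\le s}\phi_j(V)$, which gives the second bound. The same proof applies to $P^*$.

For a probability vector $f$, apply Sob$(K)$ to the set of its $\lfloor s^{1.3}\rfloor$ largest entries. This gives $\|f\|^2\le CK\mathcal E(f)+Cs^{-1.3}$. With $m=\lceil s^{1+b/20}\rceil$ we obtain
$$\|Q_m^*f\|^2\le s^{-b/50}\|f\|^2+Cs^{-1.3}.$$
Iterate a bounded number of times. ∎

### 3.3 Following the new cycles

From now on a *ring* means a ring used by $\tau$. It *touches* the two ends of its edge. The step from $x$ to $\pi x$ *meets* the rings crossed by the $\tau$-particle started at $\sigma x$. Each ring is met by exactly two steps.

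A ring is *crowded* if another ring has an end within $\sigma$-distance $u$ of one of its ends. Let $\hat\pi$ be defined like $\pi$, but without the rings on minor edges.

Consider a piece of $\pi$-orbit that meets no crowded ring and does not lie in a $\pi$-cycle of length at most $2u$. It follows $\hat\pi$, except that at a ring on a minor edge it either skips at most $u$ sites or goes once round a $\sigma$-cycle of length at most $u$. So if it meets $n^{O(1)}$ rings, it differs from a $\hat\pi$-segment in at most $n^{O(1)}u$ sites.

We shall reveal clocks adaptively. If at most $W$ edges are designated, each before the relevant part of its clock is revealed, then the number of rings found on them is dominated by a Poisson variable of mean $\rho W$. Every exploration is stopped once it finds $n^3$ rings. The bounds below show that w.o.p. this does not happen.

W.o.p. the following hold.

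* **(R1)** Each $\sigma$-segment of length at most $s$ is touched by at most $\log^2s$ rings. Each $\sigma$-segment in $\Lambda$ of length at least $s\log^2s$ is touched by a ring on a contact.
* **(R2)** For $T\le k\le10T'$, each $\pi$- or $\hat\pi$-segment of length at most $k$ meets at most $Ck/s$ rings.
* **(R3)** Each $\pi$-segment of length at most $10T'$ meets $O(\log s)$ crowded rings.

Indeed, (R1) follows from Poisson tail bounds and (D$_s$). For (R2), a followed particle finds new rings at rate at most $2d$ during a total time $k\rho$.

For (R3), whenever a ring is found, designate and reveal all edges touching a site within $\sigma$-distance $u$ of its ends. At most $n^{O(1)}u$ edges are designated. Of two rings that crowd each other, the later one is found on a designated edge. This argument also shows that, from a given starting point, no crowded ring is met in $10T'$ steps with probability $1-n^{O(1)}s^{-1/2}$.

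Now fix one or two starting sites. Follow their $\hat\pi$-orbits one after the other, each for at most $2T'$ steps, and stop an orbit if it arrives at a starting site. At the step from $x$, reveal the connected cluster of non-minor rings at $\sigma x$. A site has been *seen* if it is a starting site, one of the sites $\sigma x$, or in a revealed cluster. We use four terms.

* The *origins* are the starting sites and, for each cluster, its sites other than the one at which it was first entered.
* A newly created origin is *close* if its cluster has more than one ring, or if it is within $\sigma$-distance $T$ of a site already seen, including the entry site.
* A *return* is a step at which $\sigma x$ is an origin.
* An *incident* is a return, or the creation of an origin that is close or lies outside $\Lambda$.

Every second visit to a cluster is a return, and there is at most one return at each origin.

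**Lemma 3.4.** *W.o.p. there are $O(\log s)$ incidents, and every return is at an origin that lies outside $\Lambda$ or within $\sigma$-distance $T$ of another origin. With probability $1-n^{O(1)}s^{-a/2}$ there is no close origin.*

*Proof.* By (2), at most $n^{O(1)}s^{1-a/2}$ revealed edges could create a close origin by a single ring. At most $n^{O(1)}$ edges could enlarge a cluster. By (1), at most $n^{O(1)}s^{1-a/8}$ edges could create an origin outside $\Lambda$. This proves the claims about origins.

Consider a return at $z\in\Lambda$. Go backwards along $\sigma$ from $z$ until the first origin $z_-$. A visited site that is not an origin is either untouched by the revealed rings, or is the entry site of a cluster. In both cases its $\sigma$-predecessor was visited too. So all sites between $z_-$ and $z$ were visited.

A step can end at the entry site of a cluster only if that cluster has several rings or the step is a return. Thus, while there have been at most $\log^2s$ returns, only $O(\log^2s)$ sites between $z_-$ and $z$ are touched by non-minor rings. By (R1) this arc has length $O(s\log^4s)<T$. In particular $z_-\ne z$.

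The non-starting origins that are not close are more than $T$ apart from each other and from the starting sites. Hence only $O(\log s)$ origins are within distance $T$ of another origin. By induction the number of returns stays $O(\log s)$. ∎

**Corollary 3.5.** *Each of the following has probability at most $n^{O(1)}s^{-a/2}$:*

(a) *$y\notin\Lambda'$, for a given $y\in\Lambda$;*

(b) *$d_\pi(x,y)\le T'$, for a given contact $xy$;*

(c) *$t<|\mathcal C_\pi(y)|\le T'$, for any given site $y$.*

*Proof.* Start from the given site or sites. We may assume that no ring is within $\sigma$-distance $u$ of them, that no crowded ring is met, and that no origin is close. Then there is no return in $\Lambda$. This excludes (a) and (b).

In (c), the $\hat\pi$-orbit of $y$ closes after between $t/2$ and $2T'$ steps, so $y\notin\Lambda$. Suppose this orbit enters $\Lambda$, for the first time through a ring $e$. To close, it must come back to the short $\sigma$-cycles that it visited before. Doing so through a new ring creates a close origin, and doing so through $e$ is a return in $\Lambda$. Both are excluded. So the orbit stays in $O(\log s)$ cycles of length at most $T$, and it is shorter than $t/2$. ∎

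**Proof of strong (C$_t$).** First consider disjoint $\hat\pi$-segments $\gamma,\gamma'$ of length at most $2t$. Fix their starting points and lengths, and explore $\gamma$ first. Divide $\gamma'$ into windows of $\lceil T\rceil+1$ steps. Call a window *heavy* if it has more than $s^{1-a}/n$ edges to $\gamma$.

A window without incidents ends in $\Lambda$. Condition on the exploration up to its end. If the next two windows contain no incident, they form a possible path of $X$.

Fix such a path, with $J\le n^3$ jumps, and let $d_i$ be the number of contacts available at step $i$. For $\hat\pi$ to follow it, each jump edge must have one ring and the other available contacts none. By (2), at most $n^{O(1)}s^{1-a/2}$ of these edges have been revealed before they are needed. The conditional probability of the path is therefore at most $(1+o(1))\rho^J\exp(-\rho\sum d_i)$. This is at most twice its probability under $X$.

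By Lemma 3.3 and double stochasticity, the expected number of edges from $X$ to $\gamma$ during the second of these two windows is at most $CTs^{-0.65}t^{1/2}$. So, with conditional probability at least $1-s^{-1/10}$, either an incident occurs in the two windows or the second one is not heavy.

There are at most $n$ windows. Treating even and odd windows separately and using Lemma 3.4, we find that w.o.p. only $O(\log s)$ are heavy. The same holds with $\gamma$ and $\gamma'$ exchanged.

By (R2), each window consists of $O(n^{1/10})$ $\sigma$-segments of length at most $s$. Apply (C$_s$) to each pair of heavy windows. It follows that $\gamma$ and $\gamma'$ are joined by $O(n^{1/5}s^{1-a}\log^2s)$ edges.

By (R3), a $\pi$-segment of length at most $t$ differs in $n^{O(1)}u$ sites from a union of $O(\log s)$ $\hat\pi$-segments. For disjoint $\pi$-segments these unions overlap in at most $n^{O(1)}u$ sites, which we discard. The total number of edges is at most $n^{1/3}s^{1-a}\le t^{1-a-b/2}$. ∎

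### 3.4 Concentration

Call two blocks *near* if some $\pi$-segment of length at most $3T'$ passes within $\sigma$-distance $s$ of both. Here we count all sites visited during $\tau$. An edge is near $B$ if it touches a block near $B$. An edge is *rung* if it carries a ring.

**Lemma 3.6.** *Let $M_B,M_e$ be deterministic positive semidefinite matrices, indexed by blocks and edges, of dimension at most $N$ and norm at most $\eta\in[1/s,1]$. Assume $\sum M_B+\rho\sum M_e\le n^{O(1)}I$. Let $q_B$ be random matrices such that $q_B$ is unchanged by altering the clock of an edge not near $B$, and*
$$0\le q_B\le n^{O(1)}\Big(\sum_{B'\text{ near }B}M_{B'}+\sum_{e\text{ rung, near }B}M_e\Big).$$
*Then w.o.p. $\|\sum q_B-\mathbb E\sum q_B\|\le n^{O(1)}\sqrt\eta$.*

*Proof.* Under (R1), the steps passing within $\sigma$-distance $s$ of a block form $O(\log^2s)$ $\pi$-segments. So under (R1) and (R2), each block is near $n^{O(1)}$ blocks and $n^{O(1)}$ rung edges. By [14], w.o.p. $\sum_{e\text{ rung}}M_e\le n^{O(1)}I$. All our matrices are polynomially bounded. In estimating moments of $\mathbf V$ we may therefore assume these properties both before and after resampling one clock.

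Resample the clock of $e$. The set of blocks near $e$ does not change, because orbits are unchanged until they reach $e$. Two blocks that become near each other must both be near $e$.

Consequently $\sum q_B$ changes by $Y-Y'$, where $0\le Y,Y'\le G_e$. Here $G_e$ is $n^{O(1)}$ times the sum of $M_e$ and the matrices of all blocks and rung edges within two nearness steps of $e$, in the original configuration. We have $\|G_e\|\le n^{O(1)}\eta$ and $(Y-Y')^2\le4\|G_e\|G_e$.

The clock changes with probability at most $\rho+1_{e\text{ rung}}$. Thus
$$\mathbf V\le n^{O(1)}\eta\sum_e(\rho+1_{e\text{ rung}})G_e\le n^{O(1)}\eta\Big(\sum_B M_B+\sum_{e\text{ rung}}M_e+\rho\sum_e M_e\Big)\le n^{O(1)}\eta I.$$
Apply [10] with arbitrarily large fixed $k$, and then Markov's inequality with an extra factor $n$. ∎

**Proof of strong (M$_t$).** Fix a block $B_0$. For $B\ne B_0$ let $wM_B$ be the number of edges from $B_0$ to $B$. Let $wq_B$ count those whose end in $B$ has $\pi$-cycle length in $(t,T']$. Apply Lemma 3.6 with $\eta=Cw^{-a}$, together with Corollary 3.5(c). W.o.p. there are at most $n^{O(1)}s^{1-a/2}$ such edges.

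By (R1) and (C$_s$), at most $Cs^{1-a}\log^4s$ edges inside $B_0$ join different $\pi$-cycles. A $\pi$-segment of length at most $t$ intersects $n^{O(1)}$ blocks. Finally, by (C$_t$) it has at most $C(T'/t)t^{1-a}$ pairs with $t<d_\pi\le T'$. The total is at most $t^{1-a/3}$. ∎

**The hypotheses of Lemma 3.2.** Let $\mathcal D$ be the union of the blocks of $\Lambda$ that are touched by a ring or are not contained in $\Lambda'$. By Corollary 3.5(a), $\mathbb P(B\subset\mathcal D)\le Cp/n$.

Condition 1 follows from Lemma 3.6, with the same $M_B$ as above and $q_B=1_{B\subset\mathcal D}M_B$.

For condition 2, work on block-constant functions modulo constants, with squared norm $\mathcal E(h)$. Let $M_B$ be the part of $\mathcal E(Ah)$ that is lost when $B$ alone is deleted. By (3), $\|M_B\|\le Cs^{-a/2}$ and $\sum M_B\le CnI$. So w.o.p.
$$\sum_{B\subset\mathcal D}M_B\le(Cp+o(1))I,$$
with $C$ independent of $p$. We fix $p$ so that $Cp<\delta$.

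For condition 3, take a $\pi$-segment of length $t$ in $\Lambda'$. Each touched block that it intersects contains an end of the segment or an end of a ring that it meets. So it has $O(nw)=O(s)$ sites in touched blocks. By (R3) and Lemma 3.4 it has $O(T\log^2s)$ sites outside $\Lambda$. All its other sites lie in $\Lambda\setminus\mathcal D$.

### 3.5 The gain in energy

Put $\omega_j=2(t-j)_+/t^2$ and $\Phi(F)=\sum_{j\ge1}\omega_j\phi_j(F)$. Stationarity gives $\sqrt{\phi_{i+j}}\le\sqrt{\phi_i}+\sqrt{\phi_j}$ and $\sqrt{\phi_i}\le\sqrt{\phi_j}+\sqrt{\phi_{i+j}}$. Hence
$$\phi_i(F)\le C\Phi(F)\qquad(i\le2t).\tag{6}$$

Call $(x,j)$ *regular* if $x,\pi^jx\in\Lambda\setminus\mathcal D$ and the $j$ steps from $x$ meet at most $n^3$ rings, all uncrowded and all on contacts or minor edges. Define
$$\mathcal T(F)=\sum_{(x,j)\text{ regular}}\omega_j\,(F(\pi^jx)-F(x))^2.$$

**Lemma 3.7.** *Let $h\mapsto F$ be a fixed linear map from a Euclidean space of dimension at most $N$ to block-constant functions on $\Lambda$. Assume $\mathcal E(F)\le C|h|^2$ and $(\operatorname{osc}F)^2\le Cs^{-1-a/2}|h|^2$. Then w.o.p., simultaneously for all $h$,*
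$$\mathcal T(F)\ge\Phi(F)-\frac Cn\big(\Phi(F)+|h|^2\big).$$

*Proof.* Let $M_B=s(F(B^+)-F(B))^2$, where $B^+$ is the block after $B$. For a contact $e=xy$ let $M_e=s(F(x)-F(y))^2$. These quadratic forms in $h$ have norm at most $Cs^{-a/2}$, and $\sum M_B+\rho\sum M_e\le CnI$.

Along a regular piece of orbit, ignoring its excursions out of $\Lambda$, the value of $F$ changes $n^{O(1)}$ times. Each change occurs on passing to the next block or across a rung contact. By Cauchy–Schwarz, Lemma 3.6 applies with $q_B$ the part of $\mathcal T$ having $x\in B$. So it suffices to prove the inequality for $\mathbb E\mathcal T(F)$.

Run $X$ for $\lceil2T'\rceil$ steps. Its jumps cut the path into $\sigma$-segments, which we call *stretches*. Call the path *simple* if

* it has at most $n^2$ jumps, more than $2u$ steps apart;
* each stretch has length at most $T/10$;
* different stretches are at $\sigma$-distance more than $T/2$.

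*Paths that are not simple contribute little.* Condition on any one transition, and generate the path forwards and then backwards from it. In both directions each available contact is crossed with probability $\rho$. By (D$_s$), w.o.p. no stretch is too long. By (2), a jump lands within distance $T$ of an earlier stretch with probability at most $n^{O(1)}s^{-a/2}$. Two jumps occur within $2u$ steps with probability at most $n^{O(1)}u/s$. So the conditional probability of not being simple is at most $n^{O(1)}s^{-a/2}$.

Now $(F(X_i)-F(X_0))^2$ is at most the sum of the squared increments times the number of nonzero increments. That number is at most $n^{O(1)}(1+\#\text{jumps})$. Also $\phi_1(F)\le C\mathcal E(F)/w$. For $i\le t$ we obtain
$$\mathbf E\big[(F(X_i)-F(X_0))^2;\text{not simple}\big]\le n^{O(1)}s^{-a/2}\,t\,\phi_1(F)\le\mathcal E(F)/n.$$

*Jumps close to the ends contribute little.* By (6) we may discard the terms with $i<4w$. Let $E_i$ be the event that there is a jump within $2w$ steps of time $0$ or of time $i$. Split $[0,i]$ at $2w$ and $i-2w$.

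Given the middle part of the path, $E_i$ has probability at most $C/n$. So the middle increment contributes at most $C\Phi(F)/n$ on $E_i$.

On each end part use Cauchy–Schwarz as above. The number of nonzero increments there is at most $C(1+\#\text{jumps})$. Transitions without a jump have total squared increment at most $C\mathcal E(F)$, and given such a transition the expectation of $(1+\#\text{jumps})1_{E_i}$ is at most $C/n$. Transitions with a jump have total squared increment at most $Cw\rho\,\mathcal E(F)$. Thus
$$\mathbf E\big[(F(X_i)-F(X_0))^2;E_i\big]\le C(\Phi(F)+\mathcal E(F))/n.$$

*The remaining paths are followed by $\pi$.* Fix a simple path outside $E_i$. Consider the event that each of its jump edges has exactly one ring, and that no other contact touching its stretches is rung. This event has probability at least $1-C\rho n^2$ times the probability of the path. For a given starting point, different paths give disjoint events.

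Given this event, all of the following hold with probability at least $1-C/n$:

* there are at most $n^3$ rings touching the stretches;
* all of them are on contacts or minor edges, by (1);
* none is crowded, since the expected number of crowded ones is at most $n^{O(1)}u/s$;
* the blocks of $X_0$ and $X_i$ are untouched.

Then $\pi$ follows the path, up to its deviations at minor edges, for more than $T'$ distinct sites. So $X_i=\pi^jX_0$ with $(X_0,j)$ regular and $|j-i|\le n^3u$. Since $\omega_j\ge\omega_i-2n^3u/t^2$, summing over paths and over $i$ proves the lemma. ∎

**End of the proof of Proposition 3.1.** Apply Lemma 3.7 to $F=Ah$ with $|h|^2=\mathcal E(h)$. Given $f$, take $h$ as in (4). Then
$$\mathcal T(F)\le C\mathcal E'(f)+C\|f-F\|^2_{\Lambda\setminus\mathcal D}\le C\mathcal E'(f),$$
so $\Phi(F)\le C\mathcal E'(f)$. By (6) and Lemma 3.3, $V=Q_tF$ satisfies (5). Lemma 3.2 completes the proof. ∎

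### 3.6 Iteration

Fix a scale $s_0$, a torus with $N$ at most a fixed power of $s_0$, and a time $\theta_*\in[1,s_0^{4000}]$. Call $\theta$ an *$s$-time* if $\theta\in(\theta_*+\mathbb Z/N)\cap[\theta_*-s^{-1/2},\theta_*]$.

Let $\mathcal I(r_0)$ be the event that, for every $s\in[\sqrt{s_0},s_0^2]$ and every $s$-time $\theta$, the permutation $\pi_\theta$ satisfies at scale $s$
$$(\mathrm C_s),\quad(\mathrm M_s),\quad(\mathrm D_s),\quad\mathrm{Sob}(s_0^{3\varepsilon}),\quad\mathrm{Ext}(r_0),\quad|\Lambda|\ge N^{0.99}.$$

**Proposition 3.8.** *W.o.p., either $\mathcal I(r_0)$ fails or the following holds. For every $t\in(s_0^2,N^{3(1+b)/4}]$ and every $t$-time $\theta$, the permutation $\pi_\theta$ satisfies the strong forms of (C$_t$), (M$_t$), (D$_t$), and*
$$\mathrm{Sob}(C's_0^{3\varepsilon}),\qquad\mathrm{Ext}(r_0t^{C_0}),\qquad|\Lambda|\ge N^{0.99}/C'.$$
*The constant $C'$ may depend on the fixed power, but $C_0$ depends only on $d$.*

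*Proof.* Induct on $t$. Put $s=\lfloor t^{1/(1+b)}\rfloor\le N^{3/4}$ and choose $\rho\in\mathbb Z/N$. Then $\theta-\rho$ is an $s$-time and $\sigma=\pi_{\theta-\rho}$ satisfies (H). Apply Proposition 3.1 conditionally on $\sigma$. Lemma 2.2(a), at time $\theta$, gives strong (D$_t$).

Each scale is reached in a bounded number of steps, which gives $C'$. W.o.p. no particle moves further than $\Delta=s_0^{5000}$. The logarithms of the successive scales $t_j$ decrease geometrically, so $\prod_j(t_j\Delta)^C\le t^{C_0}$. ∎

## 4. The first scales

**Proposition 4.1.** *Let $s_0=\lceil\beta^{1/3000}\rceil$ and $|\theta_*-\beta|\le1$. Let $L\ge\beta$ be at most a fixed power of $\beta$. As $\beta\to\infty$, the event $\mathcal I(\beta^C)$ holds w.o.p. Moreover $\mathbb P(|\mathcal C(0)|\le s_0)\le2\beta^{-1/3}$ at time $\theta_*$.*

*Proof.* Fix $s\in[\sqrt{s_0},s_0^2]$ and an $s$-time $\theta$. Write $\pi=\pi_\theta$ and $\lambda=\log\beta$.

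*Revealing a few particles.* Fix at most $\beta^{1/100}$ particles, and cut time into intervals of length $\sqrt\beta$. Condition on the process up to the start of an interval. By [8], at any time in its second half, two given particles are within distance $3$ with probability at most $C\beta^{-3/4}$. Hence, except with probability $e^{-c\sqrt\beta}$, all the particles are at mutual distance at least $4$ for a total time at least $c\beta$. By a union bound, w.o.p. this holds for every set of that size.

Reveal trajectories with this property. The clocks of edges not incident to the revealed particles remain Poisson. So the conditional law of another particle evolves by the heat equation on the free sites, and is permuted when a revealed particle jumps. Its $\ell^2$ norm never increases. While the revealed particles are separated, the free sites satisfy the Nash inequality with a uniform constant. Thus the conditional probability of any given final position is at most $C\beta^{-3/4}$.

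Now name at most $\beta^{1/100}$ sites in advance, and query $\pi(x)$ adaptively for at most $\beta^{1/100}$ sites $x$. Call an answer a *coincidence* if it is within distance $\lambda^3$ of a site that has been named, queried or previously returned. Each query gives a coincidence with conditional probability at most $\beta^{-1/2}$. Therefore, apart from the exceptional event above,
$$\mathbb P(\text{at least }j\text{ coincidences})\le\beta^{-j/3}.\tag{7}$$
This proves the bound for $\mathcal C(0)$. By union bounds it also shows that w.o.p. the following hold.

(a) For $j\le s^{13}$, any union of $j$ disjoint segments of length at most $2s$ contains at most $Cj\lambda$ edges. In one such segment, all but $\lambda$ sites are at mutual distance more than $\lambda^3$.

(b) Let $\gamma$ be a segment of length at most $s$, and let $Y$ be its $\lambda^2$-neighbourhood. At most $C\lambda$ sites of $Y\setminus\gamma$ lie outside $\Lambda$ or within $\pi$-distance $T$ of another site of $Y$.

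For (b), query $\gamma$ and then the forward $T$-step orbit of every site of $Y$. For each site counted in (b), either it or the next site of $Y$ on its orbit is a coincidence.

Statements (a) and (b) give (C$_s$), (M$_s$) and (D$_s$). Cut the cycles in $\Lambda$ into pieces with lengths in $[s,2s)$. Any union $S$ of at most $s^{13}$ pieces has at least $|S|$ contacts leaving it. Cheeger's inequality and Lemma 2.1(a) give FK$(C,v)$ for $v\le s^{13}$.

*Large sets.* Call a site a *defect* if it is an end of an edge that is not a contact. By (b), each cube of side $\lambda^2$ contains at most $C\lambda$ defects. In particular $|\Lambda|\ge N/2$.

Start with the defects as one-point boxes, and repeatedly replace two boxes at distance less than $4$ by their bounding box. The diameter of a box is at most four times the number of its defects, so it stays $O(\lambda)$. Let $U$ be the union of the final boxes. By (a) and (b), a segment of length $s$ in $\Lambda$ has at most $C\lambda$ sites in $U$. So there is a map $q:\Lambda\to\Lambda\setminus U$ that moves each site at most $C\lambda$ steps along its cycle.

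Given $f$, put $F=f$ off $U$. On each box let $F$ equal the value at one site of its outer shell. All edges off $U$ are contacts, so
$$\|\nabla F\|^2+\|f-f\circ q\|^2\le\lambda^C\mathcal E(f).$$
The torus Sobolev inequality gives $\|f-\bar F\|_S^2\le\lambda^C|S|^{2/3}\mathcal E(f)$. As in Lemma 2.1(c), this implies FK$(C,v)$ for $s^{13}\le v\le|\Lambda|/2$. Hence Sob$(C\log N)$ holds.

Finally, w.o.p. $q$ moves sites by lattice distance at most $\beta^2$. Redefining $F=f$ on $\Lambda\cap U$ gives Ext$(\beta^C)$. ∎

## 5. All scales

Proposition 3.8 requires the first scales to be good everywhere, which fails on a very large torus. We overcome this with a local property.

We fix large integers $C_1,C_2,C_3,C_4,\kappa$ in this order, depending only on $d$, and put $k=10\kappa$. Say that the process on the torus of side $s^{C_4}$ is *$s$-good at time $\theta$* if no particle makes more than $s^2$ jumps up to time $\theta$, and $\pi_\theta$ satisfies at scale $s$:

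* **(G1)** (C$_s$), (M$_s$) and (D$_s$);
* **(G2)** FK$(s^\varepsilon,v)$ for $v\le s^{C_3}$;
* **(G3)** every site is within distance $s^{C_1}$ of $\Lambda$, and any $x,y\in\Lambda$ with $|x-y|\le3s^{C_1}$ are joined by a network path staying within distance $s^{C_2}$ of $x$.

**Lemma 5.1.** *If $C_2$ is large given $C_1$, then Ext$(s^{C_1})$ and the bound on jumps imply (G3).*

*Proof.* Put $r=s^{C_1}$, and let $\mathsf B_R$ be the cube of radius $R$ about $x$. Let $H$ be the component of $x$ in the network restricted to $\mathsf B_{s^{C_2}}$, and suppose $y\notin H$. For $4^{-2d-2}s^{C_2}\le R\le s^{C_2}$ put
$$v(R)=\min\{|H\cap\mathsf B_R|,\ |(\Lambda\setminus H)\cap\mathsf B_R|\}\ge1.$$

For $4R\le s^{C_2}$, take the indicator of the set attaining $v(4R)$. Multiply it by a Lipschitz cutoff that equals $1$ on $\mathsf B_{2R}$ and $0$ off $\mathsf B_{3R}$, and call the result $f$. Only the cutoff contributes to the energy, so $\mathcal E(f)\le Cs^6v(4R)/R^2$.

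Extend $f$ to $\mathbb T$ by its value at a nearest point of $\Lambda$. Comparison with the extension given by Ext$(r)$ shows that this function has lattice energy at most $Cr^{d+3}\mathcal E(f)$. On $\mathsf B_R$ it is an indicator. For large $C_2$, the isoperimetric inequality therefore gives
$$v(R)^{1-1/d}\le R^{-3/2}v(4R),\qquad\text{and hence}\qquad v(R)\le CR^{-1/2}v(4R).$$
Iterating $2d+1$ times gives $v<1$ at the smallest radius, a contradiction. ∎

**Gluing.** On a torus of volume $N$ put $s_0=\lceil N^{1/\kappa}\rceil$, and fix $\theta_*$. Take a scale $s\in[\sqrt{s_0},s_0^2]$, an $s$-time $\theta$, and a cube of side $s^{C_4}$. The clocks of the edges $\{x,x+e_i\}$ with $x$ in the cube define a stirring process on a torus of that side. The associated *local failure* is the event that this process is not $s$-good at time $\theta$. There are at most $N^3$ such events.

**Lemma 5.2.** *If no local failure occurs, then $\mathcal I(s_0^{C''})$ holds, where $C''$ depends only on $d$ and $C_2$.*

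*Proof.* Particles starting well inside a cube have the same trajectories in the two processes. The properties (G1) and (G3) are local. So is (G2), because it suffices to test supports that are connected through terms of $\mathcal E$, and these have diameter at most $s^{C_3+3}$. For large $C_4$, all three therefore hold on the large torus.

By (G3), $|\Lambda|\ge N^{0.99}$ for large $\kappa$. The nearest-point extension and the paths in (G3) give Ext$(s^{C''/2})$. The torus Sobolev inequality then gives
$$\|f-\bar F\|_S^2\le Cs^{C''/2}|S|^{2/3}\mathcal E(f).$$
For large $C_3$ this implies FK$(1,v)$ for $s^{C_3}\le v\le|\Lambda|/2$. Together with (G2) and Lemma 2.1(c) we obtain Sob$(Cs^\varepsilon\log N)$, and $Cs^\varepsilon\log N\le s_0^{3\varepsilon}$. ∎

**Proposition 5.3.** *Let $\beta$ be large. For all $t\ge\beta$ and $\theta_*\in[\beta-2t^{-1/2},\beta+1]$, the process is $t$-good at time $\theta_*$ with probability at least $1-t^{-k}$.*

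*Proof.* The bound on jumps holds w.o.p. For $t\le\beta^{3\kappa}$, the claim follows from Propositions 4.1 and 3.8 and Lemmas 2.1(c) and 5.1. Here we choose $C_1$ larger than $C_0+1$ by enough to absorb the exponents in Propositions 4.1 and 3.1.

Let $t>\beta^{3\kappa}$, and assume the claim at smaller scales. Put $N=t^{dC_4}$ and $s_0=\lceil N^{1/\kappa}\rceil$. By induction each local failure has probability at most $s_0^{-k/2}\le N^{-5}$. So these probabilities sum to at most $N^{-2}$.

*Resampling.* As long as some local failure occurs, resample all clocks in its cube.

Fix a sequence of local failures. The events that they occur in turn, each just before its cube is resampled, depend on disjoint sets of independent clocks, namely those discarded at each stage. The final configuration is independent of all these events and has the original law. Summing over sequences gives two facts.

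* The probability of $k$ or more resamplings is at most $N^{-2k}$.
* The output lies in any given event with at most twice the original probability of that event.

The output has no local failure. Let $\sigma$ be its permutation at time $\theta_*$. By Lemma 5.2 and the second fact, w.o.p. $\sigma$ satisfies the conclusions of Proposition 3.8. In particular it satisfies (H) at scale $t$.

Let $\pi$ be the true permutation at time $\theta_*$. W.o.p. no particle of the output makes more than $s_0^{5000}$ jumps. So $\pi$ and $\sigma$ agree except near the resampled cubes. For large $\kappa$, with probability at least $1-t^{-k}/2$, all of the above holds and they differ at no more than $t^{b/100}$ sites.

*Stability.* We show that $\pi$ then satisfies (G1)–(G3). Use the notation of Section 3.1 with $s=t$. Each $\pi$-segment is a union of at most $t^{b/100}+1$ $\sigma$-segments. So strong (C$_t$) for $\sigma$ gives (C$_t$) for $\pi$.

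Let $E$ be the union of the blocks within $\sigma$-distance $2T$ of a site where $\pi\ne\sigma$. For either permutation, $E$ is a union of $n^{O(1)}$ segments of length at most $t$. For $y\notin E$, the $T$-step orbits of $y$ agree in both directions.

Thus pairs $(x,y)$ with $y\notin E$ are controlled by strong (M$_t$) and strong (D$_t$) for $\sigma$. Pairs with $y\in E$ add at most $n^{O(1)}t^{1-a}$ to the count in (M$_t$), by (C$_t$) for $\pi$. They add at most $n^{O(1)}t^{1-a/2}$ to the count in (D$_t$), by (2). This proves (G1).

Apply Lemma 3.2 with $\mathcal D=E\cap\Lambda$, noting that $\Lambda\setminus E=\Lambda'\setminus E$. Condition 1 follows from (2). The lost terms have total weight at most $n^{O(1)}t$, so condition 2 follows from (3). For condition 3, a $\pi$-segment of length $t$ in $\Lambda'$ has at least $t$ contacts by (D$_t$), and only $o(t)$ of them end in $E$ by (C$_t$).

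Since $s=t$, (5) holds with $V=Ah$. Hence $\pi$ satisfies Sob$(CC's_0^{3\varepsilon})$ and Ext$(s_0^{C''}t^{C_0+C})$, with $C=C(d)$. For large $\kappa$ these imply (G2) and Ext$(t^{C_1})$. Lemma 5.1 gives (G3). ∎

## 6. Proofs of the theorems

### 6.1 Proof of Theorem 1

Let $s\ge\beta$ and $\theta\in[\beta,\beta+1]$. Proposition 5.3, Lemma 2.2(b) and translation invariance give
$$\mathbb P\big(s<|\mathcal C(0)|\le T(s)\big)+\mathbb P\big(s<d_{\pi_\theta}(0,e_1)\le T(s)\big)\le Cs^{-a/4}\tag{8}$$
on the torus of side $s^{C_4}$. By locality, (8) also holds on all larger tori and on $\mathbb Z^d$. Summing over successive scales gives
$$\mathbb P(s<|\mathcal C(0)|<\infty)\le Cs^{-a/4},$$
uniformly in $\theta$. So $m$ is a locally uniform limit of continuous functions.

On the torus of side $\lceil\beta\rceil^{C_4}$, Propositions 4.1 and 3.8 and Lemma 2.2(b) give (8) for $\beta^{1/3000}\le s\le\beta$ as well. Proposition 4.1 bounds the probability of a still shorter cycle. By locality, $1-m(\beta)\le\beta^{-c}$. Ergodicity gives infinite cycles almost surely. ∎

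### 6.2 Contacts are uniformly spread

Fix $\beta\ge\beta_0$ and $\theta\in[\beta,\beta+1]$, and let $L\to\infty$. Apply Proposition 5.3, Lemma 5.2 and Proposition 3.8 with $s_0=\lceil N^{1/\kappa}\rceil$. The conclusions of Proposition 3.8 hold with probability at least $1-1/N$. In particular (8) holds on $\mathbb T$ at all scales from $\beta$ up to
$$t=\lfloor N^{3(1+b)/4}\rfloor.$$

Write $\pi=\pi_\theta$, and let primes refer to this scale. Then $N^{3/4}\le T'\le N^{4/5}$. Let $J'$ be the adjacency matrix of the contacts of $\pi$, and put $\Gamma=\langle1,J'1\rangle$. When (D$_t$) holds, $\Gamma\ge|\Lambda'|$.

With a fixed threshold in place of $T'$, the quantities $|\Lambda'|$ and $\Gamma$ obey the law of large numbers, by locality. The bound (8) lets us send that threshold to infinity. Thus, in probability,
$$|\Lambda'|/N\to m(\theta),\qquad\Gamma/(2dN)\to\alpha(\theta).\tag{9}$$
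In particular $\alpha\ge m/(2d)>0$. Also $\alpha<1$, since $0$ is a fixed point with positive probability.

**Lemma 6.1.** *With probability at least $1-N^{-c}$ the following holds. Let $f,g:\mathbb T\to[-1,1]$ each change value at most $10N/T'$ times along the cycles of $\pi$, and let $\bar f,\bar g$ be their means over $\Lambda'$. Then*
$$\langle f,J'g\rangle=\Gamma\bar f\bar g+O(N^{1-c}).$$

*Proof.* Write $\pi=\tau\sigma$ as in the last step of the iteration, so that $s\ge N^{3/4}/2$. Let $J$ be the contact matrix of $\sigma$. Let $\Pi$ be block averaging on $\Lambda$, and let $\Pi_0$ be the projection onto $1_\Lambda$. Put $G=\Pi J\Pi$ and $F=(I-\Pi_0)Gh$, extended by zero off $\Lambda$.

By (C$_{2w}$), $\|Gh\|_\infty^2\le Cw^{-1-a}\|h\|^2$. So Lemma 3.7 applies with $|h|=\|h\|$.

Sob$(K)$ with $S=\Lambda$ and Lemma 3.3 give $\|Q_mF\|^2\le CK(s/m)\|F\|^2$. Since
$$\sum_{i\ge0}\omega_iP^i=2t^{-2}\sum_{m\le t}mQ_m,$$
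it follows that $\Phi(F)\ge(2-n^{-1/3})\|F\|^2$.

Let $Wf=t^{-1}\sum_{j<t}f\circ\pi^j$. Then w.o.p.
$$\|WF\|^2=\|F\|^2-\tfrac12\sum_j\omega_j\|F\circ\pi^j-F\|^2\le\|F\|^2-\tfrac12\mathcal T(F)\le Cn^{-1/3}\|h\|^2.$$
That is, $\|W(I-\Pi_0)G\|\le N^{-c}$.

We have $W^*f=f$ outside $O(Nt/T')$ sites, and likewise for $g$. Applying the last bound on both sides of $G$ gives
$$\langle f,Gg\rangle=\langle\Pi_0f,J\Pi_0g\rangle+O(N^{1-c}).$$
The functions $f$ and $g$ are constant on all but $O(N/s)$ blocks, and those blocks cover $O(N/n)$ sites. So we may replace $G$ by $J$ on the left.

It remains to replace $J,\Lambda$ by $J',\Lambda'$. They differ in $O(N^{1-c})$ edges and sites in expectation, for three reasons.

* By Corollary 3.5, a site of $\Lambda$ or a contact of $\sigma$ loses that status with probability at most $N^{-c}$.
* By Lemma 2.2(b), only $O(N^{1-c})$ sites and edges have cycle length or $\sigma$-distance in $(u,T]$.
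* A $\sigma$-cycle or $\sigma$-arc of length at most $u$ is touched by a ring with probability $O(u/s)$.

Markov's inequality completes the proof. ∎

### 6.3 Long cycles are macroscopic

Let $\mu_l$ be the fraction of sites in cycles longer than $l$.

**Lemma 6.2.** *At time $\beta$, for each $\eta>0$, we have $\mathbb E[\mu_{T'}^2-\mu_{\eta N}^2]\le C\eta+o(1)$.*

*Proof.* Fix $l\ge T'$, and put
$$\Psi=\sum_{\mathcal C}\psi(|\mathcal C|/l),\qquad\psi(z)=z(3-z)_+.$$
Then $0\le\Psi\le3N^{1/4}$. A merger never increases $\Psi$. Merging a cycle with length in $(l,2l]$ with a cycle longer than $l$ decreases it by at least $1$. A split whose smaller part has length $x$ increases it by at most $(6x/l)1_{x<3l}$.

We first count the contacts with $d_\pi<3l$. Cut the cycles in $\Lambda'$ into randomly rotated arcs with lengths of order $l$ and at least $10l$, leaving shorter cycles whole. Give the arcs independent random signs, and apply Lemma 6.1 with $f=g$ equal to these signs. Each contact in question lies within one arc with probability at least $1/2$, while $\mathbb E\bar f^2\le Cl/|\Lambda'|$. So there are at most $Cl+O(N^{1-c})$ such contacts.

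Splits with $x\le T'$ increase $\Psi$ at expected rate $O(N^{1-c})$. This is immediate for $x\le\sqrt{T'}$ and follows from (8) for larger $x$.

Next apply Lemma 6.1 to the indicators of the cycles with length in $(l,2l]$ and of the cycles longer than $l$. Subtracting the contacts within one cycle, we obtain
$$\frac{d}{d\theta}\mathbb E\Psi\le Cl+O(N^{1-c})-\frac N2\,\mathbb E[(\mu_l-\mu_{2l})\mu_l].$$

Integrate over $[\beta,\beta+N^{-0.6}]$. On this interval the law of $\pi_\theta$ changes by $O(N^{-0.1})$ in total variation, because the Poisson law of the total number of rings does. Hence at time $\beta$,
$$\mathbb E[\mu_l^2-\mu_{2l}^2]\le2\,\mathbb E[(\mu_l-\mu_{2l})\mu_l]\le Cl/N+O(N^{-c}).$$
Sum over $l=2^jT'\le\eta N$. ∎

### 6.4 Proof of Theorem 2

Let $\xi(\pi)$ be the decreasing list of the cycle lengths exceeding $T'$, divided by their sum. By (9) and Lemma 6.2, the laws of $\xi(\pi_\beta)$ are tight in $\ell^1$ on the space of partitions of $1$.

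Apply one further transposition along a uniformly random edge. If the edge is not a contact, then $\xi$ changes by $O(T'/|\Lambda'|)=o(1)$ in $\ell^1$. By (9), the edge is a contact with conditional probability tending to $\alpha=\alpha(\beta)$.

Cut the cycles longer than $\eta N$ into arcs of length about $\eta^2N$. Apply Lemma 6.1 to the indicators of these arcs and of the rest of $\Lambda'$. The pair of arcs containing the two ends of a random oriented contact has, up to $o(1)$ in total variation, the same law as for two independent uniform sites of $\Lambda'$.

Now let $\eta\to0$ and use Lemma 6.2. Conditionally on $\pi_\beta$, the new value of $\xi$ can be coupled, with $\ell^1$ error tending to zero in probability, with one step of the kernel
$$\mathcal K_\alpha=(1-\alpha)I+\alpha\mathcal K,$$
where $\mathcal K$ is the split-and-merge kernel. This kernel is Feller in $\ell^1$.

Adding a fixed number of random transpositions changes the law of $\pi_\beta$ by $O(N^{-1/2})$ in total variation. So every subsequential limit of the law of $\xi(\pi_\beta)$ is invariant under $\mathcal K_\alpha$. Since $\alpha>0$, it is invariant under $\mathcal K$, and it equals $\mathsf{PD}(1)$ by [2].

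The same total variation bound shows that the coupling remains valid after any fixed number of transpositions. The successive values of $\xi$ therefore converge to the stationary chain with kernel $\mathcal K_\alpha$. On the time scale $\beta+t/(dN)$, transpositions arrive as an independent Poisson process of rate one. Hence $\xi$ converges to $(\zeta(\alpha t))_{t\ge0}$.

Finally, by (9), $\mathbf p^L/m(\beta)$ and $\xi$ differ in $\ell^\infty$ by a quantity tending to zero in probability, uniformly on compact time intervals. ∎

## References

1. O. Angel, *Random infinite permutations and the cyclic time random walk*, DMTCS Proc. AC (2003), 9–16.
2. P. Diaconis, E. Mayer-Wolf, O. Zeitouni, M. Zerner, *The Poisson–Dirichlet law is the unique invariant distribution for uniform split-merge transformations*, Ann. Probab. 32 (2004).
3. D. Elboim, A. Sly, *Infinite cycles in the interchange process in five dimensions*, arXiv:2211.17023.
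4. D. Elboim, A. Sly, *Poisson Dirichlet distribution for the interchange process in five dimensions*, announced in a Princeton seminar and in A. Sly's Rollo Davidson Lecture, Cambridge, November 2024.
5. C. Goldschmidt, D. Ueltschi, P. Windridge, *Quantum Heisenberg models and their probabilistic representations*, Contemp. Math. 552 (2011).
6. A. Hammond, *Infinite cycles in the random stirring model on trees*, Bull. Inst. Math. Acad. Sin. 8 (2013).
7. D. Ioffe, B. Tóth, *Split-and-merge in stationary random stirring on lattice torus*, J. Stat. Phys. 180 (2020).
8. T. Liggett, *Interacting Particle Systems*, Springer, 1985.
9. R. Moser, G. Tardos, *A constructive proof of the general Lovász local lemma*, J. ACM 57 (2010).
10. D. Paulin, L. Mackey, J. Tropp, *Efron–Stein inequalities for random matrices*, Ann. Probab. 44 (2016); arXiv:1408.3470.
11. O. Schramm, *Compositions of random transpositions*, Israel J. Math. 147 (2005).
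12. D. Spielman, N. Srivastava, *Graph sparsification by effective resistances*, SIAM J. Comput. 40 (2011).
13. B. Tóth, *Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet*, Lett. Math. Phys. 28 (1993).
14. J. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012).
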